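\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\ran}{range}
\DeclareMathOperator*{\argmin}{argmin}

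\title{The Communication Complexity of Affinely Constrained Multi-Block Saddle Point Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study convex-concave problems whose blocks of variables belong to different agents and are coupled by affine constraints. Decomposition methods reach accuracy $\epsilon$ in $O(1/\epsilon)$ iterations, in each of which every agent sends a vector. Earlier lower bounds of this order confine the agents to oracle calls or linear spans. We prove that the cost is unavoidable for arbitrary randomized protocols, with unlimited local computation and arbitrary messages. Suppose $N$ blocks with total diameter $D$ are coupled by $n$ constraints $A\bx=a$. Put $K=\|A\|D/\epsilon$, and let $n$ exceed a fixed power of $NK$. Then the communication complexity is $\Theta(NnK)$ bits, and a protocol with $o(K)$ rounds must send $n^2/\mathrm{poly}(K)$ bits. A quantized extra-gradient method of multipliers attains the optimal numbers of bits and rounds together. The same proof shows that $N$ agents who minimize a sum of quadratics with condition number $\kappa\gtrsim N$ must exchange $\Omega(n\sqrt{N\kappa}\log(1/\epsilon))$ bits in high dimension.
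\end{abstract}

\section{Introduction}
The subject of this paper is the cost of solving, by decomposition, the convex-concave problem
\begin{equation}\label{prob:main}
\begin{aligned}
\min_{\bx\in\cX}\max_{\by\in\cY}\quad&\Phi(\bx,\by):=\sum_{i=1}^N h_i(x_i)+\Psi(\bx,\by)-\sum_{j=1}^M g_j(y_j)\\
\text{s.t.}\quad& A\bx:=\sum_{i=1}^N A_ix_i=a\in\RR^n,\qquad B\by:=\sum_{j=1}^M B_jy_j=b\in\RR^m,
\end{aligned}
\end{equation}
where $\cX=\prod_i\cX_i$ and $\cY=\prod_j\cY_j$. Each triple $(h_i,\cX_i,A_i)$ or $(g_j,\cY_j,B_j)$ is known to one agent. Zhang, Wang, Hong and Zhang \cite{ZWHZ} introduced this problem. They solved it at rate $O(1/T)$, for any number of blocks, by the extra-gradient method of multipliers (EGMM).

Decomposition leaves the data with their owners and pays for this in communication. In EGMM, as in ADMM, agent $i$ announces $A_ix_i$ in every iteration. The first constraint thus costs about $Nn/\epsilon$ numbers, sent in about $1/\epsilon$ rounds. But an agent knows its whole local problem. It could solve much harder subproblems, or send sketches, curvature information or any other encoding of its data. We ask whether some such scheme is cheaper, and prove that in high dimension none is. Two examples show the scope of the question.

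\medskip\noindent\textbf{Shared resources and games.}
When $A\bx=a$ is a budget for $n$ resources, the multipliers are prices and the vectors $A_ix_i$ are demands. The question is whether any negotiation can be shorter than the repeated exchange of prices and demands. It arises also for two opposing players with private strategy sets.

\medskip\noindent\textbf{Distributed learning.}
The dual of a multi-block minimization problem has the form $\min_\lambda\sum_i f_i(\lambda)$, with $f_i$ private to agent $i$. For condition number $\kappa$, accelerated gradient descent uses $O(\sqrt\kappa\log(1/\epsilon))$ rounds. Randomized incremental methods exchange $O((N+\sqrt{N\kappa})\log(1/\epsilon))$ vectors \cite{LZ}. The question is whether the factor $\sqrt\kappa$ belongs to the problem or only to gradient methods.

\medskip\noindent\textbf{Related works.}
Direct ADMM can fail with three blocks \cite{CHYY,XW}, so EGMM is our reference method. Existing lower bounds fall into two groups.

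\medskip\noindent\textbf{Bounds for restricted algorithms.}
Sharp bounds are known for first-order and proximal oracles, both for saddle point problems \cite{OX,ZHZ,KB,NDPDG} and for finite sums \cite{WS,LZ}. Arjevani and Shamir \cite{AS} proved the bound $\Omega(\sqrt\kappa\log(1/\epsilon))$ on rounds under a span assumption on the local computations. Without that assumption they treated a single round. The bounds for networks \cite{SBBLM} and for compressed communication \cite{HHY} also restrict the algorithm. The restrictions matter: the hard instances are typically explicit chains, which an unrestricted agent can simply describe to the others.

\medskip\noindent\textbf{Bounds for arbitrary protocols.}
Tsitsiklis and Luo \cite{TL} began the study of the bit complexity of convex optimization and proved a bound of order $n\log(1/\epsilon)$ for two agents. Korhonen and Alistarh \cite{KA} extended it to $N$ agents. Bounds of order $n^2$ are known for linear problems without a moderate bound on conditioning or precision \cite{VWW,GLPSWY}. To our knowledge, no earlier bound for arbitrary protocols contains the iteration count, $K$ or $\sqrt\kappa$, as a factor.

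\medskip\noindent\textbf{Contributions.}
The lower bounds below require the dimension to exceed a fixed polynomial in the other parameters.
\begin{itemize}
\item Finding $\bx\in\cX$ with $\|A\bx-a\|\le\epsilon$ takes $\Omega(NnK)$ bits. It also takes $\Omega(K)$ rounds, unless $\Omega(n^2/K^{12})$ bits are sent (Theorem \ref{thm:main}).
\item EGMM keeps its rate with $O(1)$ bits per transmitted coordinate (Theorem \ref{thm:upper}). The bit complexity is therefore determined up to an absolute constant (Corollary \ref{cor:tight}). The same is true for two-player games (Corollary \ref{cor:game}).
\item Strongly convex distributed minimization takes $\Omega(n\sqrt{N\kappa}\log(1/\epsilon))$ bits. The round bound of \cite{AS} holds without the span assumption, unless the communication is nearly quadratic in $n$ (Theorem \ref{thm:sc}).
\end{itemize}
The proof borrows several ideas. Revealing a hidden chain link by link comes from pointer chasing \cite{NW}. The chain realizes the usual tridiagonal hard instance \cite{Nes} inside a random matrix, which we condition on matrix-vector products in the manner of \cite{BHSW}. The use of transport inequalities in converse proofs goes back to Marton \cite{Mar}. The auxiliary Gaussian observations come from stochastic localization \cite{Eld,EM}. The main new step is Lemma \ref{lem:bits}: it takes $\Omega(Nn)$ bits to advance along the chain by one link, whatever was sent before.

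\medskip\noindent\textbf{Organization.}
Section \ref{sec:model} defines the model. Section \ref{sec:lower} proves the lower bounds for one-sided problems. Section \ref{sec:upper} treats the general problem, and Section \ref{sec:sc} the strongly convex case. Two lemmas on random projectors are proved in the Appendix.

\medskip\noindent\textbf{Notations.}
The norms $\|\cdot\|$ are Euclidean or spectral, and $\|\cdot\|_F$ is the Frobenius norm. We put $\hat\xi=\xi/\|\xi\|$, with $\hat0=0$. The symbol $\lesssim$ hides an absolute constant. We use the Donsker--Varadhan inequality
\begin{equation}\label{eq:DV}
\EE_{\PP}f\le \KL(\PP\|\PP_0)+\log\EE_{\PP_0}\exp f .
\end{equation}
A uniform unit vector $\omega\in\RR^p$ satisfies
\begin{equation}\label{eq:sphere}
\EE\exp\ip{\theta}{\omega}\le \exp(\|\theta\|^2/(2p)),\qquad \PP(|\ip{\theta}{\omega}|>t\|\theta\|)\le 2\exp(-pt^2/2).
\end{equation}

\section{Protocols and the $\epsilon$-saddle point condition}\label{sec:model}
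\begin{assumption}\label{ass}
The sets $\cX_i,\cY_j$ are compact and convex and contain $0$. The functions $h_i,g_j$ are finite, convex and lower semicontinuous on them. The function $\Psi$ is convex-concave with $L$-Lipschitz gradient on the whole space. The constraints are feasible, $\|A\|,\|B\|\le\sigma$, and $\cX\times\cY$ has diameter at most $D$. The data $\Psi,a,b,L,\sigma,D$ and all dimensions are public.
\end{assumption}

For $\rho>0$ we measure accuracy by
\[
\mathcal E_\rho(\bar\bx,\bar\by)=\max_{\by\in\cY,\,B\by=b}\Phi(\bar\bx,\by)-\min_{\bx\in\cX,\,A\bx=a}\Phi(\bx,\bar\by)+\rho\|A\bar\bx-a\|+\rho\|B\bar\by-b\|.
\]
This is the criterion of \cite{ZWHZ}. They show that, for bounded $\Phi$, under Slater's condition and for large $\rho$, the inequality $\mathcal E_\rho\le\epsilon$ gives an $O(\epsilon)$-saddle point.

\begin{definition}[Protocol]
The agents write bits on a board that all can read. The board determines whether the protocol stops and, if not, who writes next. The next bit is any measurable function of the board and the writer's data. At the end, each agent outputs a point of its own set, as a function of the board and its data. A randomized protocol may also use a public random seed.

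The protocol uses $C$ bits if it never writes more. It uses $T$ rounds if the board consists of $T$ batches, each containing one self-delimiting message per agent, which depends only on that agent's data and on earlier batches.
\end{definition}

Each bit is charged once, however many agents read it. Each bit also constrains the data of only one agent. Induction on the bits gives the only property of protocols that we need.

\begin{lemma}\label{lem:rect}
In a deterministic protocol, the data that produce a given initial segment of the board form a product set. Hence independent data remain independent given that segment.
\end{lemma}

\section{One-sided affinely constrained problems}\label{sec:lower}
The lower bounds already hold when $\by$ is absent and $\Phi=0$, that is, for the problem
\begin{equation}\label{prob:feas}
\text{find }\bx\in\cX\text{ such that } A_1x_1+\dots+A_Nx_N=a .
\end{equation}

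Fix integers $N\ge2$ and $k\ge1$. Put $\bar k=900k$ and $q=1/(N-1)$, so that $1<qN\le2$. Let $n=Nd$ be at least a sufficiently large absolute power of $Nk$.

We call a random scalar or vector $Z$ \emph{negligible} if $\EE\|Z\|\le (Nk)^cn^{-1/c}$ for an absolute constant $c$. We write $Z\approx Z'$ if $Z-Z'$ is negligible, and $Z\lessapprox Z'$ if $(Z-Z')_+$ is negligible. Negligibility is preserved by square roots, by sums of $(Nk)^{O(1)}$ terms, and by factors bounded by $(Nk)^{O(1)}$.

\subsection{The hard instance and its hidden chain}
Let $\nu_0$ be the uniform law on orthogonal projectors of rank $d$ in $\RR^n$. The agents hold independent $P_1,\dots,P_N\sim\nu_0$. Their task will be to write a fixed unit vector $e$ approximately as $\sum_iu_i$, with $u_i\in\ran P_i$. The matrices $R_i=\sqrt q\,(I-NP_i)$ satisfy
\begin{equation}\label{eq:R}
\EE R_i=0,\qquad \|R_i\|\le\sqrt N,\qquad R_i^2=I-(N-2)\sqrt q\,R_i,\qquad \sqrt q\,P_iR_i=-P_i .
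\end{equation}

We now define a chain of vectors, used only in the analysis. Put $v_{0,i}=e$ and $E_{0,i}=\{0\}$. For $0\le j<\bar k$, let $v'$ be the normalized projection of $v_{j,i}$ on $E_{j,i}^\perp$. Define $\alpha=\alpha_{j+1,i}\in(0,1)$ and a unit vector $\omega_{j+1,i}\perp v'$ by
\[
P_iv'=\alpha v'-\sqrt{\alpha(1-\alpha)}\;\omega_{j+1,i}.
\]
Then set
\[
E_{j+1,i}=E_{j,i}+\operatorname{span}\{v',\omega_{j+1,i}\},\qquad v_{j+1,i}=\sqrt q\sum_{l\ne i}\omega_{j+1,l}.
\]
Each agent thus acts on the sum of the \emph{other} agents' previous vectors. Let $\cH_j$ be the $\sigma$-field generated by all $\alpha_{t,i},\omega_{t,i}$ with $t\le j$.

\begin{lemma}\label{lem:chain}
The chain is almost surely well defined. Given $\cH_j$, the $P_i$ are independent. Each $P_i$ acts on the $2j$-dimensional space $E_{j,i}$ as a known projector of rank $j$, and on $E_{j,i}^\perp$ as a uniform projector of rank $d-j$. Denote this law by $\nu_{j,i}$. Given $\cH_j$, the vector $\omega_{j+1,i}$ is a function of $P_i$ and is uniform on the unit sphere of a subspace of dimension at least $n/2$. Moreover,
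\[
\EE\|R_iv_{j,i}-\omega_{j+1,i}\|^2\lesssim N^2k/n .
\]
\end{lemma}

The proof is in Appendix \ref{app:chain}. It follows that distinct vectors among $e$ and the $\omega_{j,i}$ have an inner product with mean $0$ and second moment at most $2/n$. So these vectors are orthonormal up to negligible errors. Put $w_0=qNe$, and $w_j=\sqrt q\sum_i\omega_{j,i}$ for $j\ge1$. Then $\sum_iv_{j,i}=w_j/q$. For $0\le j<\bar k$, the lemma and \eqref{eq:R} give
\begin{gather}
P_iv_{j,i}\approx\frac1N\Big(v_{j,i}-\frac{\omega_{j+1,i}}{\sqrt q}\Big),\qquad \sum_iP_iv_{j,i}\approx\frac{w_j-w_{j+1}}{qN},\label{eq:primal}\\
P_iw_{j+1}\approx P_i(v_{j+1,i}-v_{j,i}).\label{eq:dual}
\end{gather}

\subsection{What a message reveals about a projector}
Let $W(\mu)$ be the quadratic Wasserstein distance, in Frobenius norm, between $\nu_0$ and a law $\mu$ on projectors of rank $d$. The next lemma is proved in Appendix \ref{app:couple}.

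\begin{lemma}\label{lem:couple}
For $j\le\bar k$ we have $W(\mu)^2\lesssim k+\KL(\mu\|\nu_{j,i})/n$. In particular, if $\Pi$ takes at most $2^C$ values, then $\EE\,W(\Law(P_i\mid\cH_j,\Pi))^2\lesssim k+C/n$.
\end{lemma}

A perturbation of small Frobenius norm barely affects a random vector that is spread over many directions. We use this to discard the whole past of a protocol. In the following lemma, $X$ stands for the data of the other agents, and $J$ for the recent bits of the owner of $P$.

\begin{lemma}\label{lem:key}
Let $P$ be a random projector of rank $d$. Put $R=\sqrt q(I-NP)$ and $W=W(\Law P)$. Suppose $P$, $X$ and $\eta\sim\mathcal N(0,I_n)$ are independent. Let $Y=\sqrt\tau\,\omega(P,X)+\eta$, where $\|\omega\|\le1$ and $\tau\ge1$. Let $J=J(P,X)$ take values in a finite set $\mathcal J$. Suppose $\xi=\xi(X,J)$ and $\theta=\theta(X,J,Y)$ satisfy
\[
\|\xi\|\le2\sqrt N,\qquad\|\theta\|\le1,\qquad \EE[\xi\xi^\top\mid P]\preceq\gamma I .
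\]
\begin{itemize}
\item[(a)] If $|\mathcal J|=1$, then $\EE|\ip\theta{R\xi}|\lesssim N\big(W\sqrt\gamma+\sqrt{\tau/n}\big)$.
\item[(b)] If $\log|\mathcal J|\le n/64$, then
$\EE\big(|\ip\theta{R\xi}|-|\ip{\hat\xi}{R\xi}|-\tfrac14\|R\xi\|\big)_+\lesssim N\big(W\sqrt\gamma+\tau/n\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Couple $P$ optimally with $P'\sim\nu_0$, keeping $(P,P')$ independent of $(X,\eta)$. Put $R'=\sqrt q(I-NP')$. Conditioning on $(P,P')$ gives
\[
\EE\|(R-R')\xi\|^2\le\gamma\,\EE\|R-R'\|_F^2\le2N\gamma W^2 .
\]
Both integrands are $3$-Lipschitz in the vector $R\xi$, so we may replace $R$ by $R'$. Let $\PP$ be the law of $(P',X,Y)$ and $\PP_0$ the law of $(P',X,\eta)$. The shift in $Y$ has norm at most $\sqrt\tau$, so $\KL(\PP\|\PP_0)\le\tau/2$. Under $\PP_0$, the projector $P'$ is uniform and independent of $(X,Y)$.

(a) For fixed $\theta$ and $\xi$, the variable $\ip\theta{R'\xi}$ is a centered $O(N)$-Lipschitz function of a Haar rotation. By concentration on $SO(n)$, recalled in Appendix \ref{app:couple},
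$\EE_{\PP_0}\exp(cn\ip\theta{R'\xi}^2/N^2)\le2$ for an absolute $c>0$. Now \eqref{eq:DV} gives $\EE\ip\theta{R'\xi}^2\lesssim N^2\tau/n$.

(b) Fix $X$, $Y$ and an element of $\mathcal J$. These fix $\xi$ and $\theta$. Let $u$ be the component of $R'\xi$ orthogonal to $\xi$. Under $\PP_0$ its law is rotation invariant in $\xi^\perp$. By \eqref{eq:sphere}, the inequality $|\ip\theta u|>\|u\|/4$ has probability at most $2\exp(-(n-1)/32)$. Let $\mathcal B$ be the event that it holds for some element of $\mathcal J$. Then $\PP_0(\mathcal B)\le3\exp(-n/64)$. Taking $f=(n/64)\mathbf 1_{\mathcal B}$ in \eqref{eq:DV} gives $\PP(\mathcal B)\lesssim\tau/n$. The integrand is at most $2N$. It vanishes outside $\mathcal B$, whichever value $J$ takes.
\end{proof}

\subsection{A measure of progress}
Fix a deterministic protocol and cut its board into $S$ consecutive phases. Let $\Pi_s$ be the board after $s$ phases. Take independent $\eta_{j,i}\sim\mathcal N(0,I_n)$ and a parameter $\tau\ge1$. For $1\le j\le k$ define
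\begin{gather*}
Y_{j,i}=\sqrt\tau\,\omega_{j,i}+\eta_{j,i},\qquad \cF_j^s=\cH_{j-1}\vee\sigma(\Pi_s,Y_{j,1},\dots,Y_{j,N}),\\
\bar\omega_{j,i}^s=\EE[\omega_{j,i}\mid\cF_j^s],\qquad \Sigma_{j,i}^s=\Cov(\omega_{j,i}\mid\cF_j^s),\qquad
\beta_j(s)=\frac1N\sum_i\EE\|\bar\omega_{j,i}^s\|^2\in[0,1].
\end{gather*}
Thus $\beta_j(s)$ measures how well level $j$ can be predicted from the board and the earlier levels. The observations $Y_{j,i}$ carry little information, but they force the prediction error to be spread over many directions.

By Lemmas \ref{lem:rect} and \ref{lem:chain}, the pairs $(P_i,\eta_{j,i})$ are independent given $(\cH_{j-1},\Pi_s)$. Under this conditioning, $\alpha_{j,i}$, $\omega_{j,i}$ and $Y_{j,i}$ are functions of the $i$-th pair. Hence \emph{the $P_i$ are independent given $\cF_j^s$}, and $\bar\omega_{j,i}^s$ depends only on $(\cH_{j-1},\Pi_s,Y_{j,i})$.

\begin{lemma}\label{lem:pin}
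For all $j,s,i$ and every set $\mathcal I$ of agents,
\begin{gather}
\EE\Big\|\sum_{l\in\mathcal I}\bar\omega_{j,l}^s\Big\|^2=\sum_{l\in\mathcal I}\EE\|\bar\omega_{j,l}^s\|^2,\qquad \beta_j(0)\le\frac{2\tau}n,\label{eq:add}\\
\EE[\Sigma_{j,i}^s\mid\cH_{j-1},\Pi_s]\preceq\frac I\tau,\qquad\int_1^\infty\EE\|\Sigma_{j,i}^s\|_F^2\,d\tau\le1 .\label{eq:pin}
\end{gather}
Moreover, $z=v_{j,i}-\EE[v_{j,i}\mid\cF_j^s]$ satisfies
\begin{equation}\label{eq:spread}
\EE[zz^\top\mid\cH_{j-1},\Pi_s,P_i]\preceq I/\tau .
\end{equation}
\end{lemma}

\begin{proof}
We have $\EE\|\sum_{\mathcal I}\omega_{j,l}\|^2=|\mathcal I|$, and variances given $\cF_j^s$ add. Subtracting proves the identity in \eqref{eq:add}. Given $\cH_{j-1}$, the mutual information between $\omega_{j,i}$ and $Y_{j,i}$ is at most $\tau/2$. By \eqref{eq:DV} and \eqref{eq:sphere}, a law on the unit sphere of $\RR^p$ with divergence $\Delta$ from uniform has a mean of squared norm at most $2\Delta/p$. This bounds $\beta_j(0)$.

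The first bound in \eqref{eq:pin} follows by comparing the conditional mean with the estimator $Y_{j,i}/\sqrt\tau$. The second follows by integrating the standard identity
\[
\frac{d}{d\tau}\,\EE\big\|\EE[\omega\mid\sqrt\tau\omega+\eta]\big\|^2=\EE\big\|\Cov(\omega\mid\sqrt\tau\omega+\eta)\big\|_F^2,
\]
which holds for bounded $\omega$ \cite{Eld,EM}. Finally, $\Cov(v_{j,i}\mid\cF_j^s)=q\sum_{l\ne i}\Sigma_{j,l}^s$, and $z$ is independent of $P_i$ given $(\cH_{j-1},\Pi_s)$. This proves \eqref{eq:spread}.
\end{proof}

\subsection{Protocols with few rounds}
\begin{lemma}\label{lem:rounds}
Let $N=2$, and suppose the protocol uses $C$ bits in $S<k$ rounds. Take the rounds as phases and $\tau=\sqrt{kn+C}$. Then
\[
\beta_k(S)\lesssim k\big((kn+C)/n^2\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
We may assume $\tau\le n$. Fix $j<k$ and $s<S$, and let $\{i,l\}=\{1,2\}$. Here $R_i$ is orthogonal and $v_{j,i}=\omega_{j,l}$. Put $z=\omega_{j,l}-\bar\omega_{j,l}^s$ and $\theta=\bar\omega_{j+1,i}^{s+1}$.

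Condition on $\cH_{j-1}$, $\Pi_s$, $\alpha_{j,i}$, $\omega_{j,i}$ and the message of agent $i$ in round $s+1$. Then $P_i$ is independent of $X=(P_l,\eta_{j,l})$, and $X$ determines $z$, $\cH_j$ and $\Pi_{s+1}$. Therefore $P_i$ has law $\Law(P_i\mid\cH_j,\Pi_{s+1})$, and $\theta$ is a function of $(X,Y_{j+1,i})$. By \eqref{eq:spread}, Lemma \ref{lem:key}(a) applies with $\gamma=1/\tau$. Together with Lemma \ref{lem:couple} it gives
\[
\EE|\ip\theta{R_iz}|\lesssim\sqrt{(k+C/n)/\tau}+\sqrt{\tau/n}=2\sqrt{\tau/n}.
\]
By Lemma \ref{lem:chain} and $\tau\ge k$,
\[
\EE\|\theta\|^2=\EE\ip\theta{\omega_{j+1,i}}\le\EE\ip\theta{R_i\bar\omega_{j,l}^s}+O(\sqrt{\tau/n})\le\tfrac12\EE\|\theta\|^2+\tfrac12\EE\|\bar\omega_{j,l}^s\|^2+O(\sqrt{\tau/n}).
\]
Hence $\beta_{j+1}(s+1)\le\beta_j(s)+O(\sqrt{\tau/n})$. Iterate this down to $\beta_{k-S}(0)\le2\tau/n$.
\end{proof}

\subsection{Protocols with few bits}
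If rounds are not limited, a little information may travel through many levels within one phase. The next proof shows that it shrinks by a constant factor at each level.

\begin{lemma}\label{lem:bits}
Suppose the protocol uses $C\le2^{-15}Nnk$ bits. Take phases of $\lfloor Nn/2048\rfloor$ bits, where the last phases may be shorter or empty. Then, for some $\tau\in[\sqrt n,2\sqrt n]$,
\begin{equation}\label{eq:rec}
\beta_{j+1}(s+1)\lessapprox\tfrac12\beta_j(s)+\tfrac12\beta_j(s+1)\qquad(1\le j<k,\ 0\le s<S).
\end{equation}
Consequently $\beta_k(S)\lessapprox3\exp(-k/5)$.
\end{lemma}

\begin{proof}
We can take $S\le k/8+1$. By \eqref{eq:pin}, some $\tau\in[\sqrt n,2\sqrt n]$ satisfies
\[
\sum_{j,s,i}\EE\|\Sigma_{j,i}^s\|_F^2\le Nk(S+1)/\sqrt n .
\]
Fix this $\tau$, and fix $j,s,i$. Write $R=R_i$, $v=v_{j,i}$ and $\theta=\bar\omega_{j+1,i}^{s+1}$. Decompose
\[
v=\bar v+z,\qquad z=\xi+\zeta,\qquad\text{where}\quad\bar v=\EE[v\mid\cF_j^s],\quad\xi=\EE[z\mid\cF_j^{s+1}].
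\]
The part $\bar v$ is known before the phase, $\xi$ is learned during it, and $\zeta$ remains unknown. All these vectors have norm at most $2\sqrt N$.

\emph{Step 1: the conditioning.} For $t\in\{s,s+1\}$, let $\cG^t=\cF_j^t\vee\sigma(\alpha_{j,i},\omega_{j,i})$. Put $X=(P_l)_{l\ne i}$ and $Y=Y_{j+1,i}$. Given $\cG^t$, the variables $P_i$ and $X$ are independent, $X$ has the same law as given $\cF_j^t$, and $X$ determines $\cH_j$. So the conditional law of $P_i$ is $\Law(P_i\mid\cH_j,\Pi_t)$. By Lemma \ref{lem:couple}, its distance $W$ from $\nu_0$ satisfies $\EE W^2\lesssim Nk$. By the choice of $\tau$, the variable $\gamma_t=\|\Cov(v\mid\cF_j^t)\|$ is negligible. We will apply Lemma \ref{lem:key} conditionally, with $\gamma=\gamma_t$. By Cauchy--Schwarz its error terms are negligible.

\emph{Step 2: the unknown part.} Apply Lemma \ref{lem:key}(a) to the vector $z$ given $\cG^s$, with test vector $z/(2\sqrt N)$. Apply it also to the vector $\zeta$ given $\cG^{s+1}$, with test vectors $\zeta/(2\sqrt N)$, $\xi/(2\sqrt N)$ and $\theta$. We obtain
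\begin{equation}\label{eq:small}
\ip z{Rz}\approx0,\qquad\ip\zeta{R\zeta}\approx0,\qquad\ip\xi{R\zeta}\approx0,\qquad\ip\theta{R\zeta}\approx0 .
\end{equation}
The first three relations imply $\ip\xi{R\xi}\approx0$. Now use \eqref{eq:R} and $\ip{\hat\xi}{R\xi}^2\le\sqrt N|\ip\xi{R\xi}|$ to get
\begin{equation}\label{eq:iso}
\|Rz\|^2\approx\|z\|^2,\qquad\|R\xi\|\approx\|\xi\|,\qquad\ip{\hat\xi}{R\xi}\approx0 .
\end{equation}

\emph{Step 3: the newly learned part.} Call agent $i$ \emph{heavy} if it writes more than $n/64$ bits in phase $s+1$, and let $H_i$ be the indicator of this event. Put $\phi=\theta-R\bar v$. We claim that
\begin{equation}\label{eq:light}
(1-H_i)\,|\ip\phi{R\xi}|\lessapprox\tfrac14\|\phi\|\|\xi\| .
\end{equation}
Fix a $(1/n)$-net, with at most $(3Nn)^n$ points, of the ball of radius $N$. Let $\chi$ be a point of the net nearest to $R\bar v$, and condition on $\cG^s$ and $\chi$. Given $\cG^s$, the point $\chi$ is a function of $P_i$, so $P_i$ and $X$ remain independent. The expected divergence of the law of $P_i$ from $\nu_{j,i}$ grows by at most $n\log(3Nn)$. Thus $\EE W^2\lesssim Nk+\log(Nn)$, and the error terms remain negligible.

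Let $J$ be the string written by agent $i$ in the phase if $H_i=0$, and a special symbol otherwise. It takes at most $2^{n/64+1}\le\exp(n/64)$ values. If $H_i=0$, then $(X,J)$ determines $\Pi_{s+1}$. In that case it determines $\xi$ and, together with $Y$, also $\theta$. By conditional independence, $\xi=\EE[z\mid\cF_j^{s+1},P_i]$. Jensen's inequality therefore gives
\[
\EE[\xi\xi^\top\mid\cF_j^s,P_i]\preceq\EE[zz^\top\mid\cF_j^s,P_i]\preceq\gamma_sI .
\]
So Lemma \ref{lem:key}(b) applies to the vector $(1-H_i)\xi$, with the normalization of $(1-H_i)(\theta-\chi)$ as test vector. Combining it with \eqref{eq:iso} and $\|\chi-R\bar v\|\le1/n$ proves \eqref{eq:light}.

For a heavy agent we use $|\ip\phi{R\xi}|\lessapprox\|\phi\|\|\xi\|$, which follows from \eqref{eq:iso}. Maximizing over $\|\phi\|$ in each case yields
\begin{equation}\label{eq:gain}
2\ip\phi{R\xi}-\|\phi\|^2\lessapprox\big(\tfrac1{16}+H_i\big)\|\xi\|^2 .
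\end{equation}

\emph{Step 4: the prediction error.} By Lemma \ref{lem:chain},
\[
1-\EE\|\theta\|^2=\EE\|\omega_{j+1,i}-\theta\|^2\approx\EE\|Rz-\phi\|^2
=\EE\big[\|Rz\|^2+\|\phi\|^2-2\ip\phi{R\xi}-2\ip\phi{R\zeta}\big].
\]
Given $\cF_j^{s+1}$, the vector $\zeta$ is centered and independent of $P_i$. Hence $\EE\ip{R\bar v}{R\zeta}=0$, and $\EE\ip\phi{R\zeta}\approx0$ by \eqref{eq:small}. We now write $z^{(i)},\xi^{(i)}$ for $z,\xi$. From \eqref{eq:iso} and \eqref{eq:gain},
\begin{equation}\label{eq:one}
\EE\|\bar\omega_{j+1,i}^{s+1}\|^2\lessapprox1-\EE\|z^{(i)}\|^2+\EE\big[(\tfrac1{16}+H_i)\|\xi^{(i)}\|^2\big].
\end{equation}

\emph{Step 5: averaging over agents.} Put $\Gamma=\beta_j(s+1)-\beta_j(s)$ and $\xi_l=\bar\omega_{j,l}^{s+1}-\bar\omega_{j,l}^s$. The $\xi_l$ are martingale increments. So \eqref{eq:add} gives $\EE\|\sum_{\mathcal I}\xi_l\|^2=\sum_{\mathcal I}\EE\|\xi_l\|^2$ for every $\mathcal I$, and $\sum_l\EE\|\xi_l\|^2=N\Gamma$. Therefore
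\[
\frac1N\sum_i\EE\|z^{(i)}\|^2=1-\beta_j(s),\qquad\frac1N\sum_i\EE\|\xi^{(i)}\|^2=\Gamma .
\]
For every $i$ we also have
\[
\|\xi^{(i)}\|^2\le2q\Big(\Big\|\sum_l\xi_l\Big\|^2+\sum_l\|\xi_l\|^2\Big).
\]
The right side does not depend on $i$ and has mean $4qN\Gamma\le8\Gamma$. At most $N/32$ agents are heavy, so $\frac1N\sum_i\EE[H_i\|\xi^{(i)}\|^2]\le\Gamma/4$. Averaging \eqref{eq:one} now gives $\beta_{j+1}(s+1)\lessapprox\beta_j(s)+\frac5{16}\Gamma$. As $\Gamma\ge0$, this implies \eqref{eq:rec}.

Finally, let $\delta$ be a negligible number that bounds $2\tau/n$ and all the errors in \eqref{eq:rec}. Induction on $j$, starting from $\beta_1(s)\le1$ and $\beta_j(0)\le\delta$, gives
\[
\beta_j(s)\le2^s(3/4)^{j-1}+j\delta .
\]
It remains to note that $2^{k/8+1}(3/4)^{k-1}\le3\exp(-k/5)$.
\end{proof}

\subsection{The lower bounds}
\begin{lemma}\label{lem:sol}
\begin{itemize}
\item[(a)] With probability at least $0.99$, there are $u_i^*\in\ran P_i$ with $\|u_i^*\|<2\sqrt{\bar k/N}$ and $\|\sum_iu_i^*-e\|<2/\sqrt{\bar k}$.
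\item[(b)] Let $\tau\ge\sqrt n$. If $u_i=u_i(\Pi_S,P_i)\in\ran P_i$ and $\|u_i\|\le k/\sqrt N$, then
\[
\PP\Big(\Big\|\sum_iu_i-e\Big\|\le6/\sqrt{\bar k}\Big)\lessapprox 7k\sqrt{\beta_k(S)} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take $u_i^*=\sum_{j<\bar k}(1-j/\bar k)P_iv_{j,i}$. By \eqref{eq:primal} and near orthonormality,
\[
\|u_i^*\|\lessapprox\sqrt{\bar k}\,\frac{1+\sqrt{N-1}}N\le\sqrt{2\bar k/N},\qquad
\Big\|\sum_iu_i^*-e\Big\|\approx\frac1{qN\bar k}\Big\|\sum_{j=1}^{\bar k}w_j\Big\|\lessapprox\frac1{\sqrt{\bar k}} .
\]
Now apply Markov's inequality to the sum of the errors.

(b) Let $\mathcal S$ be the event in question, and put $y=e+\sum_{j=1}^kw_j$. By \eqref{eq:dual}, $P_iy\approx P_iv_{k,i}$. Also $\ip ye\approx1$ and $\|y\|\lessapprox\sqrt{3k}$. Since $6\sqrt{3k/\bar k}<0.35$,
\[
0.65\cdot\mathbf 1_{\mathcal S}\lessapprox\mathbf 1_{\mathcal S}\sum_i\ip y{u_i}\approx\mathbf 1_{\mathcal S}\sum_i\ip{v_{k,i}}{u_i}.
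\]
By \eqref{eq:spread}, replacing $v_{k,i}$ by its mean given $\cF_k^S$ changes the last sum negligibly. With $\bar\omega_i=\bar\omega_{k,i}^S$, the sum becomes
\[
\sqrt q\,\Big\langle\sum_l\bar\omega_l,\sum_iu_i\Big\rangle-\sqrt q\sum_i\ip{\bar\omega_i}{u_i}.
\]
We have $\sum_i\|u_i\|^2\le k^2$, and $\|\sum_iu_i\|\le2$ on $\mathcal S$. Cauchy--Schwarz and \eqref{eq:add} give $0.65\,\PP(\mathcal S)\lessapprox(2+k)\sqrt{2\beta_k(S)}$, which implies the claim.
\end{proof}

\begin{theorem}[Lower bounds for arbitrary protocols]\label{thm:main}
There are absolute constants $c_0,c_1>0$ with the following property. Let $N\ge2$, $K=\sigma D/\epsilon\ge c_0$ and $n\ge(NK)^{c_0}$. Suppose a randomized protocol uses $C$ bits. Suppose that, on every instance of \eqref{prob:feas} satisfying Assumption \ref{ass} and Slater's condition, it achieves $\|A\bar\bx-a\|\le\epsilon$ with probability at least $1/2$. Then:
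\begin{itemize}
\item[(i)] $C\ge c_1NnK$.
\item[(ii)] If the protocol uses at most $c_1K$ rounds, then $C\ge c_1n^2/K^{12}$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $k=\lfloor K/54000\rfloor$. Padding with zero rows lets us assume that $N$ divides $n$. Let the columns of $U_i$ be an orthonormal basis of $\ran P_i$, chosen as a function of $P_i$. Consider the instance
\begin{equation}\label{eq:inst}
\sum_{i=1}^NU_ix_i+\frac{x_0}{\bar k}=e,\qquad\|x_i\|\le2\sqrt{\bar k/N},\qquad\|x_0\|\le2\sqrt{\bar k},
\end{equation}
where $x_0\in\RR^n$ is part of the first agent's block. The squared diameter is $32\bar k$. By Lemma \ref{lem:sol}(a), Slater's condition holds with probability at least $0.99$.

To bound $\|A\|$, realize $P_i$ as the projector on the range of a standard Gaussian matrix $G_i\in\RR^{n\times d}$. The singular values of an $n\times p$ Gaussian matrix, $p\le n$, lie within $\sqrt p+t$ of $\sqrt n$, except with probability $2\exp(-t^2/2)$ \cite{DS}. So, with probability at least $0.99$, every $G_i^\top G_i\succeq(n/16)I$ and $\|[G_1,\dots,G_N]\|\le\frac94\sqrt n$. In that case $\sum_iP_i\preceq81I$ and $\|A\|\le10$.

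With probability at least $0.98$, the instance is therefore admissible with parameters $10$ and $6\sqrt{\bar k}$ in place of $\sigma$ and $D$. Since $60\bar k\le K$, after rescaling the protocol solves it to accuracy $1/\sqrt{\bar k}$. Fix the best random seed. The resulting deterministic protocol produces $u_i=U_i\bar x_i$ with $\|\sum_iu_i-e\|\le3/\sqrt{\bar k}$, with probability at least $0.49$. For large $c_0$ we have $\|u_i\|\le k/\sqrt N$. Lemma \ref{lem:sol}(b) then gives
\begin{equation}\label{eq:must}
\beta_k(S)\gtrsim k^{-2}\qquad\text{for every }\tau\ge\sqrt n .
\end{equation}
For large $c_0$, this contradicts Lemma \ref{lem:bits} unless $C>2^{-15}Nnk$. This proves (i).

For (ii), use \eqref{eq:inst} with two agents. Give each remaining agent a zero matrix and a fixed, very short interval around $0$. Their messages are functions of the board and can be omitted. If there are fewer than $k$ rounds, Lemma \ref{lem:rounds} and \eqref{eq:must} give $kn+C\gtrsim n^2/k^{12}$. For large $c_0$ the term $kn$ can be absorbed.
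\end{proof}

\subsection{Discussion}
\noindent\textbf{Gauss--Seidel sweeps.} Only two agents are active in the proof of (ii), so a sequential sweep over all blocks can be simulated in two rounds. Part (ii) therefore also bounds the number of sweeps of ADMM-type methods, however their subproblems are chosen.

\medskip\noindent\textbf{Restriction on $n$.} The agents in \eqref{eq:inst} can publish their matrices to sufficient precision in one round of $O(n^2\log(nK))$ bits. So the exponent $2$ in (ii) is best possible, and (i) requires $n$ to be at least of order $NK$, up to a logarithm. We have not optimized the exponents $c_0$ and $12$.

\section{The quantized EGMM}\label{sec:upper}
We now match the lower bounds on the general problem \eqref{prob:main}. The device of quantizing differences is known \cite{TL,BRDRG}, and the quantizer is essentially that of \cite{QSGD}. We include the analysis because we need a bound for \eqref{prob:main} with no logarithmic loss.

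Write $\bu=(\bx,\by)$, $\bA=\mathrm{Diag}(A,B)$, $\bc=(a,b)$, $G=(\nabla_\bx\Psi,-\nabla_\by\Psi)$ and $r(\bu)=\sum_ih_i(x_i)+\sum_jg_j(y_j)$. For $z=(\bu,\lambda)$ with $\lambda\in\RR^{n+m}$, put
\[
\|z\|_H^2=s_u\|\bu\|^2+s_\lambda\|\lambda\|^2,\qquad s_u=16\Lambda,\quad s_\lambda=16\sigma D/\rho,\quad\Lambda=L+\rho\sigma/D .
\]

To quantize $w\in\RR^p$ with floor $\delta>0$, let $\ell\ge0$ be the least integer with $2^\ell\delta\ge\|w\|$. Round each coordinate independently and without bias to an adjacent multiple of $2^\ell\delta/(2\sqrt p)$. The result $\mathcal Q(w)$ satisfies
\begin{equation}\label{eq:Q}
\EE\mathcal Q(w)=w,\qquad\EE\|\mathcal Q(w)-w\|^2\le\tfrac14(\|w\|^2+\delta^2),\qquad\|\mathcal Q(w)-w\|\le\max\{\|w\|,\delta\}.
\end{equation}
It is specified by $\ell$ and an integer vector of $\ell_1$-norm at most $3p$. That vector takes $O(p)$ bits.

\medskip\noindent\textbf{Algorithm 1 (Quantized EGMM).} Each agent keeps public estimates of its block and of its contribution to $\bA\bu$, initially zero. Their floors are $\delta=D/\sqrt{(N+M)T}$ and $\sigma\delta$. Set $z_0=0$. For $t=1,\dots,2T$:
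\begin{enumerate}
\item Assemble the public estimates $\tilde\bu_{t-1}$ of $\bu_{t-1}$ and $\tilde s_{t-1}$ of $\bA\bu_{t-1}$. Put
\[
F_{t-1}=\big(G(\tilde\bu_{t-1})-\bA^\top\lambda_{t-1},\ \tilde s_{t-1}-\bc\big).
\]
\item With $t'$ the largest even integer below $t$, set
\[
z_t=\argmin_{z:\,\bu\in\cX\times\cY}\ r(\bu)+\ip{F_{t-1}}z+\tfrac12\|z-z_{t'}\|_H^2 .
\]
\item Each agent updates each estimate $\tilde w$ of a current value $w$ to $\tilde w+\mathcal Q(w-\tilde w)$, and writes the increment on the board.
\end{enumerate}
Output $\bar\bu=\frac1T\sum_{t\text{ odd}}\bu_t$. Step 2 separates over the agents, and every agent can compute $\lambda_t$ from the board. If $\Psi=0$, the estimates of the blocks are not needed.

\begin{theorem}[Convergence of quantized EGMM]\label{thm:upper}
Under Assumption \ref{ass}, Algorithm 1 satisfies
\[
\EE\,\mathcal E_\rho(\bar\bx,\bar\by)\le\frac{28(LD^2+\rho\sigma D)}T .
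\]
It uses $2T$ rounds. Each round takes $O\big(Nn+Mm+\dim\bu+(N+M)\log\log(4(N+M)T)\big)$ bits. The term $\dim\bu$ is absent if $\Psi=0$.
\end{theorem}

\begin{proof}
By the last bound in \eqref{eq:Q}, a quantized vector exceeds its floor in norm by a factor at most $1+2TD/\delta$. This bounds $\ell$ and gives the bit count.

Let $V_u=\sum_t\EE\|\bu_t-\bu_{t-1}\|^2$, $V_\lambda=\sum_t\EE\|\lambda_t-\lambda_{t-1}\|^2$ and $V=V_u+D^2$. The errors $p_t=\tilde\bu_t-\bu_t$ and $e_t=\tilde s_t-\bA\bu_t$ are martingale differences, with conditionally independent contributions from the agents. By \eqref{eq:Q},
\[
\EE\|p_t\|^2\le\tfrac12\EE\|\bu_t-\bu_{t-1}\|^2+\tfrac12\EE\|p_{t-1}\|^2+\tfrac14(N+M)\delta^2 ,
\]
and the same holds for $e_t/\sigma$. Hence
\begin{equation}\label{eq:noise}
\sum_t\EE\|p_t\|^2\le V,\qquad\sum_t\EE\|e_t\|^2\le\sigma^2V .
\end{equation}

For odd $t$, add the optimality conditions for $z_t$, tested at $z_{t+1}$, and for $z_{t+1}$, tested at $z$. Young's inequality then gives
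\begin{align*}
r(\bu_t)-r(\bu)+\ip{F_t}{z_t-z}\le{}&\tfrac12\|z_{t-1}-z\|_H^2-\tfrac12\|z_{t+1}-z\|_H^2+\|F_t-F_{t-1}\|_{H^{-1}}^2\\
&-\tfrac14\|z_t-z_{t-1}\|_H^2-\tfrac14\|z_{t+1}-z_t\|_H^2 .
\end{align*}
By \eqref{eq:noise},
\[
\sum_{t\text{ odd}}\EE\|F_t-F_{t-1}\|_{H^{-1}}^2\le\frac{12L^2V+2\sigma^2V_\lambda}{s_u}+\frac{6\sigma^2V}{s_\lambda}.
\]
If $\bA\bu=\bc$, then
\[
\ip{F_t}{z_t-z}=\ip{G(\tilde\bu_t)}{\tilde\bu_t-\bu}-\ip{G(\tilde\bu_t)}{p_t}-\ip\lambda{\bA\bu_t-\bc}+\ip{e_t}{\lambda_t-\lambda}.
\]
Unbiasedness gives $\EE\ip{e_t}{\lambda_t}=0$ and $\EE\ip{G(\tilde\bu_t)}{p_t}\le L\,\EE\|p_t\|^2$. Let $\bar p$ and $\bar e$ be the averages of $p_t$ and $e_t$ over odd $t$. Convexity-concavity, Jensen's inequality and the Lipschitz bound give
\begin{align*}
\frac1T\sum_{t\text{ odd}}\ip{G(\tilde\bu_t)}{\tilde\bu_t-\bu}&\ge\Psi(\bar\bx+\bar p_\bx,\by)-\Psi(\bx,\bar\by+\bar p_\by)\\
&\ge\Psi(\bar\bx,\by)-\Psi(\bx,\bar\by)+\ip{G(0)}{\bar p}-\sqrt2LD\|\bar p\| .
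\end{align*}
Here $\EE\bar p=0$, $T\EE\|\bar p\|\le\sqrt V$ and $T\EE\|\bar e\|\le\sigma\sqrt V$.

Sum over odd $t$. Maximize over feasible $\bu$ and over those $\lambda$ whose two parts have norm at most $\rho$. Taking expectations,
\begin{align*}
T\,\EE\mathcal E_\rho\le{}&\tfrac12s_uD^2+s_\lambda\rho^2-\tfrac14s_uV_u-\Big(\frac{s_\lambda}4-\frac{2\sigma^2}{s_u}\Big)V_\lambda\\
&+\Big(\frac{12L^2}{s_u}+\frac{6\sigma^2}{s_\lambda}+L\Big)V+\sqrt2\Lambda D\sqrt V .
\end{align*}
The bracket multiplying $V_\lambda$ is nonnegative. Since $D\le\sqrt V$, the second line is at most $4\Lambda V$. The right side is therefore at most $12\Lambda D^2+16\rho\sigma D\le28\Lambda D^2$.
\end{proof}

\begin{corollary}\label{cor:tight}
Let $K=\rho\sigma D/\epsilon\ge2c_0$, $N\ge2$ and $n\ge(NK)^{c_0}$. Consider the optimal number of bits for achieving $\EE\mathcal E_\rho\le\epsilon$ under Assumption \ref{ass}.
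\begin{itemize}
\item[(i)] For minimizing $\sum_ih_i(x_i)$ subject to $A\bx=a$, it is $\Theta(NnK)$.
\item[(ii)] Let also $M\ge2$ and $m\ge(MK)^{c_0}$. For problems \eqref{prob:main} with $LD\le\rho\sigma$ and at most $Nn+Mm$ variables, it is $\Theta((Nn+Mm)K)$.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem \ref{thm:upper} gives the upper bounds. For the lower bounds, take $\Phi=0$, place \eqref{eq:inst} on either side, and make the other side trivial. Then apply Markov's inequality and Theorem \ref{thm:main} with accuracy $2\epsilon/\rho$.
\end{proof}

We do not determine the optimal trade-off when $LD$ and $\rho\sigma$ are unrelated. The term $LD^2$ is necessary as well, however, even without affine constraints.

\subsection{Extension to two-player games}
\begin{corollary}\label{cor:game}
Let two players hold private sets $\cX,\cY\subset\RR^n$, and let $\Phi=\Psi$ be public. Put $K=LD^2/\epsilon$, and suppose $K\ge c$ and $n\ge K^c$ for a large absolute constant $c$. Then $\Theta(nK)$ bits are necessary and sufficient to reach duality gap $\epsilon$ with probability $1/2$. Any such protocol uses $\Omega(K)$ rounds or $\Omega(n^2/K^{12})$ bits.
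\end{corollary}

\begin{proof}
Theorem \ref{thm:upper} gives the upper bound. For the lower bounds, take the projectors of Section \ref{sec:lower} with two agents. Let $\Psi(x,y)=\ip{x-e}y$. Let $\cX$ be the ball of radius $\sqrt{2\bar k}$ in $\ran P_1$, and $\cY$ the ball of radius $\sqrt{\bar k}$ in $\ker P_2$. Then $L=1$ and $D^2=12\bar k$. By rescaling, it suffices to treat $\epsilon=1$.

We have $\max_y\Psi(x,y)=\sqrt{\bar k}\,\|(I-P_2)(x-e)\|$. On the event of Lemma \ref{lem:sol}(a), the value of the game is at most $2$. A gap of at most $1$ then forces $\|(I-P_2)(\bar x-e)\|\le3/\sqrt{\bar k}$. In one more round, with $O(n\log k)$ bits, the first player posts a point $\tilde x$ within $1/\sqrt{\bar k}$ of $\bar x$. The vectors $u_1=\bar x$ and $u_2=P_2(e-\tilde x)$ have norms $O(\sqrt k)$ and satisfy $\|u_1+u_2-e\|\le4/\sqrt{\bar k}$. Lemma \ref{lem:sol}(b) gives \eqref{eq:must} for the extended protocol. We conclude as in Theorem \ref{thm:main}.
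\end{proof}

\section{Gradient methods vs.\ arbitrary protocols: the strongly convex case}\label{sec:sc}
Finally we turn to the problem $\min_\lambda\sum_if_i(\lambda)$ studied in \cite{TL,AS,KA}.

\begin{theorem}\label{thm:sc}
There is an absolute constant $c$ with the following property. Let $N\ge2$, $cN\le\kappa\le1/\epsilon$ and $n\ge\epsilon^{-c}$. Agent $i$ holds a quadratic $f_i$ on $\RR^n$ whose Hessian has spectrum in $[1,\kappa]$. Let $\lambda^*$ minimize $\sum_if_i$. Suppose that, on every such instance, the final board of a randomized protocol determines a point $\bar\lambda$ such that $\|\bar\lambda-\lambda^*\|\le\epsilon\|\lambda^*\|$ with probability at least $1/2$. Then:
\begin{itemize}
\item[(i)] The protocol uses $\Omega\big(n\sqrt{N\kappa}\log(1/\epsilon)\big)$ bits.
\item[(ii)] If $N=2$, it uses $\Omega\big(\sqrt\kappa\log(1/\epsilon)\big)$ rounds or at least $\epsilon^cn^2$ bits.
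\end{itemize}
\end{theorem}

\begin{proof}
We may again assume that $N$ divides $n$. Put $\mu=N/(\kappa-1)$, and define $\varrho\in(0,1)$ by $(1-\varrho)^2=qN\mu\varrho$. Then $1-\varrho=\Theta(\sqrt{N/\kappa})$. Take
\[
f_i(\lambda)=\frac{\kappa-1}2\ip\lambda{P_i\lambda}+\frac12\|\lambda\|^2-\frac{1-\varrho+\mu}\mu\ip e\lambda,\qquad k=\Big\lfloor\frac{\log(1/\epsilon)}{2\log(1/\varrho)}\Big\rfloor .
\]
Then $k=\Theta(\sqrt{\kappa/N}\log(1/\epsilon))$. For large $c$ we have $\sqrt\epsilon\le\varrho^k\le2\sqrt\epsilon$, $k\ge15\log(1/\epsilon)$ and $Nk\le\epsilon^{-2}$. Each negligible term below then has mean at most $\epsilon^{10}$.

Let $Q=\sum_iP_i$. The minimizer satisfies $(Q+\mu I)\lambda^*=(1-\varrho+\mu)e$. By \eqref{eq:primal} and \eqref{eq:dual},
\[
Qe\approx\frac{w_0-w_1}{qN},\qquad Qw_j\approx\frac{2w_j-w_{j-1}-w_{j+1}}{qN}\quad(1\le j<\bar k).
\]
So $\lambda^\circ=e+\sum_{j=1}^{\bar k-1}\varrho^jw_j$ solves the same equation, up to a residual of norm $O(\varrho^{\bar k-1})$ and a negligible term. Since $\mu\ge\epsilon$, with probability at least $0.9$ we have
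\[
\|\lambda^*-\lambda^\circ\|\le\epsilon,\qquad\|\lambda^*\|\lesssim(1-\varrho)^{-1/2}\lesssim\epsilon^{-1/4},\qquad\ip{w_k}{\lambda^\circ}\ge\sqrt\epsilon-\epsilon,\qquad\|w_k\|\le2 .
\]
On this event, a successful output satisfies $\ip{w_k}{\bar\lambda}\ge\sqrt\epsilon/2$ and $\|\bar\lambda\|\lesssim\epsilon^{-1/4}$. Fix the best seed, and let $u$ be the normalization of $\bar\lambda$. It is a function of the board. By \eqref{eq:add} and \eqref{eq:pin}, for $\tau\ge\sqrt n$,
\[
\epsilon^{3/4}\lesssim\EE|\ip{w_k}u|\le\sqrt{2\beta_k(S)}+\sqrt{2/\tau}.
\]
Hence $\beta_k(S)\gtrsim\epsilon^{3/2}$. If $C\le2^{-15}Nnk$, Lemma \ref{lem:bits} gives $\beta_k(S)\le\epsilon^2$. If $N=2$, $C\le\epsilon^cn^2$ and there are fewer than $k$ rounds, Lemma \ref{lem:rounds} gives the same bound. Both are contradictions for large $c$.
\end{proof}

In this range, the bound in (i) has the same order as the number of real coordinates exchanged by randomized accelerated incremental methods \cite{LZ}. The round bound in (ii) is that of accelerated gradient descent. So in high dimension the factor $\sqrt\kappa$ is a property of the distributed problem, and no local computation or encoding removes it.

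\appendix
\section{Proof of Lemma \ref{lem:chain}}\label{app:chain}
We argue by induction on $j$. Given $\cH_j$, the vector $v'$ is known, so $(\alpha,\omega)=(\alpha_{j+1,i},\omega_{j+1,i})$ is a function of $P_i$ alone. Conditioning on these pairs therefore preserves independence.

The number $\alpha=\ip{v'}{P_iv'}$ has the law $\mathrm{Beta}(\frac{d-j}2,\frac{n-d-j}2)$. So it lies in $(0,1)$ almost surely, and $\EE(\alpha-1/N)^2\lesssim k/n$. The law $\nu_{j,i}$ is invariant under the orthogonal maps that fix $E_{j,i}$ and $v'$ pointwise. Hence $\omega$ is uniform on the unit sphere of their orthogonal complement, which has dimension $n-2j-1$.

Since $P_i^2=P_i$, the plane spanned by $v'$ and $\omega$ is invariant under $P_i$. On this plane, $P_i$ is a projector of rank one determined by $(\alpha,\omega)$. Given $(\alpha,\omega)$, the law of $P_i$ is invariant under the orthogonal maps that fix $E_{j+1,i}$ pointwise. So it is uniform on $E_{j+1,i}^\perp$.

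Given $\cH_j$, the vector $v_{j+1,i}$ is independent of $E_{j+1,i}$. It is a sum of independent terms, each uniform on a sphere whose dimension exceeds $\dim E_{j+1,i}$. So it lies outside $E_{j+1,i}$ almost surely. This completes the induction.

For the error bound, write
\[
R_iv'=\sqrt q\,(1-N\alpha)\,v'+N\sqrt{q\alpha(1-\alpha)}\;\omega .
\]
The two coefficients equal $0$ and $1$ at $\alpha=1/N$. Using $|\sqrt t-1|\le|t-1|$ gives $\|R_iv'-\omega\|\le3N|\alpha-1/N|$. For $j=0$ we have $v'=v_{0,i}$. For $j\ge1$, let $v''$ be the projection of $v_{j,i}$ on $E_{j,i}$. Then
\[
\|v_{j,i}-v'\|\le2\|v''\|+\big|\|v_{j,i}\|^2-1\big| .
\]
Given $\cH_{j-1}$ and $P_i$, the vectors $\omega_{j,l}$, $l\ne i$, are independent and centered, with covariance at most $(2/n)I$. Hence $\EE\|v''\|^2\le4j/n$ and $\EE(\|v_{j,i}\|^2-1)^2\le4/n$. Together with $\|R_i\|\le\sqrt N$, this proves the lemma. \qed

\section{Proof of Lemma \ref{lem:couple}}\label{app:couple}
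For $p\ge3$, Haar measure on $SO(p)$ satisfies a logarithmic Sobolev inequality with constant $O(1/p)$ in the Frobenius metric \cite[Chapter 5]{Mec}. We use two consequences. Every $1$-Lipschitz function $f$ satisfies $\EE\exp(cp(f-\EE f)^2)\le2$ for an absolute $c>0$. By \cite{OV}, every law $\mu'$ on $SO(p)$ satisfies $W_2(\mu',\mathrm{Haar})^2\lesssim\KL(\mu'\|\mathrm{Haar})/p$.

Write $\nu=\nu_{j,i}$ and $E=E_{j,i}$, and fix $P_0$ in the support of $\nu$. The law $\nu$ is the image of Haar measure on $SO(E^\perp)$ under the $2$-Lipschitz map $O\mapsto OP_0O^\top$. Pulling the density $d\mu/d\nu$ back through this map preserves the divergence. Hence $W_2(\mu,\nu)^2\lesssim\KL(\mu\|\nu)/n$.

It remains to compare $\nu$ with $\nu_0$. Draw $P'\sim\nu_0$. Choose a uniform orthonormal $j$-frame in its range and another in its kernel. Given these frames, $P'$ is uniform on their orthogonal complement. Let $O$ be an orthogonal map, depending only on the frames, that sends them to fixed orthonormal bases of $E\cap\ran P_0$ and $E\cap\ker P_0$. We can take $O$ to be the identity on the orthogonal complement of the $4j$ vectors involved. Then $OP'O^\top\sim\nu$, and
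\[
\|OP'O^\top-P'\|_F\le2\|O-I\|_F\le8\sqrt j .
\]
The triangle inequality for $W_2$ proves the first claim. For the second, the expected divergence is the conditional mutual information $I(P_i;\Pi\mid\cH_j)$, which is at most $C\log2$. \qed

\end{document}
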